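\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{\bf Optimal rates of $\Gamma$-convergence for a 2D smectics model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the smectic energy
\[
E_\e(u)=\frac12\int_\Omega \frac1\e\Big(u_z-\frac12u_x^2\Big)^2+\e u_{xx}^2\,dx\,dz
\]
on an arbitrary bounded domain, assuming only an $L^1$ bound on $u_x$. We prove an interior $\Gamma$-convergence theorem with uniform rates. Every configuration of bounded energy is within $C\e^{2/5}$, in the maximum norm, of a solution of $u_z=u_x^2/2$ whose defect energy is no larger, up to a power of $\e$. Conversely, every solution of bounded defect energy, with or without $BV$ gradient, has a recovery sequence within $C\e|\log\e|$. Both distances are optimal. We also prove compactness of $u_x$ in $L^q_{\rm loc}$ for the optimal range $q<5$, and full $\Gamma$-convergence on strictly star-shaped domains.
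\end{abstract}

\section{Introduction}

The molecules of a smectic-A liquid crystal form fluid layers which resist both compression and bending. When the layers are nearly horizontal and their displacement $u$ depends on only one horizontal variable, the two effects are described by
\begin{equation}\label{energy}
E_\e(u;\Omega)=\frac12\int_\Omega \frac1\e\Big(u_z-\frac12u_x^2\Big)^2+\e u_{xx}^2\,dx\,dz ,
\end{equation}
where $\Omega\subset\R^2$ is a bounded domain and $\e$ is the bend penetration depth. Brener and Marchenko \cite{BM} showed that the nonlinear term is needed to describe an edge dislocation. Santangelo and Kamien \cite{SK} explained their solution through a BPS decomposition of the energy into a square and a divergence.

The limit $\e\to0$ resembles that of the Aviles--Giga functional. For that problem, compactness was proved in \cite{ADM,DKMO}, lower bounds come from the entropies of Jin and Kohn \cite{JK}, and matching upper bounds for limits with $BV$ gradient were constructed in \cite{CDL,Pol}. Novack and Yan \cite{NY1} carried out this program for \eqref{energy}. Their lower bound is
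\[
E_0(u;\Omega)=|\dive\Sigma(\nabla u)|(\Omega),\qquad \Sigma(\nabla u)=\big(u_xu_z-\tfrac16u_x^3,\,-\tfrac12u_x^2\big).
\]
We use this definition when $u\in H^1_{\rm loc}(\Omega)$ satisfies $u_z=u_x^2/2$ and the divergence is a measure, and we set $E_0=\infty$ otherwise. If $\nabla u\in BV\cap L^\infty$, then
\begin{equation}\label{jumpenergy}
E_0(u;\Omega)=\int_{J_{\nabla u}}\frac{|u_x^+-u_x^-|^3}{12\sqrt{1+\frac14(u_x^++u_x^-)^2}}\,d\mathcal H^1 .
\end{equation}
They proved compactness when $u_x$ is bounded in $L^p$ for some $p>6$, and the upper bound when $\nabla u\in BV\cap L^\infty$. For periodic functions they later obtained compactness of $u_x$ in $L^q$, $q<10/3$, from the energy alone \cite{NY2}. Related questions arise for weak solutions of Burgers' equation with finite entropy production \cite{BBMN}. For bounded solutions of that kind, Marconi \cite{Mar} proved that the entropy production is rectifiable. Lamy and Otto \cite{LO} estimated the distance to an entropy solution when the positive part of the production is small.

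This paper compares $E_\e$ with $E_0$ at a fixed small $\e$, uniformly over sets of bounded energy. Let $\Omega'\Subset\Omega$, and let the constants depend on the domains and on a bound for the energy and for the $L^1$ norm of the $x$-derivative. We prove the following.
\begin{itemize}
\item \emph{Compactness} (Theorem \ref{cpt}). The $x$-derivatives are bounded in $L^5(\Omega')$ and precompact in $L^q(\Omega')$ for $q<5$. Neither the exponent $1$ in the hypothesis nor the exponent $5$ can be improved.
\item \emph{A quantitative lower bound} (Theorem \ref{lbd}). For every $v$ there is $u$, with $\nabla u\in BV\cap L^\infty$, such that
\[
\|u-v\|_{L^\infty(\Omega')}\le C\e^{2/5},\qquad E_0(u;\Omega')\le E_\e(v;\Omega)+C\e^{1/20}.
\]
\item \emph{A quantitative upper bound} (Theorem \ref{ubd}). For every $u$ there is $v$ such that
\[
\|u-v\|_{L^\infty(\Omega')}\le C\e|\log\e|,\qquad E_\e(v;\Omega')\le E_0(u;\Omega)+C(\e|\log\e|)^{1/4}.
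\]
\end{itemize}
The distance $\e^{2/5}$ is optimal (Remark \ref{opt1}). So is $\e|\log\e|$, including the logarithm, if the energy error is to be bounded by any positive power of $\e$ (Proposition \ref{opt2}).

It follows that $E_\e$ $\Gamma$-converges to $E_0$ on every strictly star-shaped domain. On every Lipschitz domain we obtain recovery sequences for all Lipschitz limits, without a $BV$ hypothesis (Theorem \ref{gamma}). We leave open the upper bound up to the boundary for unbounded gradients on general Lipschitz domains. We also do not claim that the exponents $1/20$ and $1/4$ in the energy errors are optimal.

For the lower bound, we follow approximate characteristics of $v$ and place folds along the resulting polygonal paths. A differential inequality shows that the energy of $v$ near each path pays for the fold, with the sharp constant. Generating solutions from weights placed on paths is an idea from the large deviation theory of the directed landscape \cite{DDV,DT}. For the upper bound, we solve two successive obstacle problems, one for each sign in the BPS equation. The rate $\e|\log\e|$ was known for the vanishing viscosity approximation of viscosity solutions \cite{CD,CG}, in which all folds have the same sign. Both of our arguments use a quartic div--curl identity of the kind found in \cite{DOW,LO}.

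Section \ref{sec:prelim} contains that identity. Compactness and the two bounds are proved in Sections \ref{sec:cpt}--\ref{sec:ubd}, each of which ends with the examples showing optimality. A regularity lemma is proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

We put $t=-z$, call $t$ time, and write points as $q=(t,x)$. Throughout, $\ell=|\log\e|$. The energy $E_\e(v;\Omega)$ is infinite unless $v\in H^1_{\rm loc}(\Omega)$ and $v_{xx}\in L^2(\Omega)$, and its density is denoted by $e_\e(v)$. All functions with finite $E_\e$ or $E_0$ belong to
\[
\X(\Omega)=\{v\in H^1_{\rm loc}(\Omega): v_x\in L^4_{\rm loc}(\Omega)\}.
\]
On a rectangle with sides $h^2$ in $t$ and $h$ in $x$, the mean oscillation of $v$ is at most $C(h^{1/4}\|v_x\|_4+h^{1/2}\|v_t\|_2)$. By Campanato's criterion,
\begin{equation}\label{holder}
[v]_{C^{0,1/8}(\Omega')}\le C\big(\|v_x\|_{L^4(\Omega)}+\|v_t\|_{L^2(\Omega)}\big)\qquad\text{for }\Omega'\Subset\Omega .
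\end{equation}
For $v\in\X$, define
\[
R_v=v_t+\tfrac12v_x^2,\qquad \Sigma_v=\big(\tfrac12v_x^2,\ \tfrac13v_x^3-v_xR_v\big),\qquad \mu_v=\dive_{t,x}\Sigma_v .
\]
Then $\mu_v=\dive\Sigma(\nabla v)$. We call $v$ a \emph{solution} if $R_v=0$ a.e. If $v_{xx}\in L^2_{\rm loc}$, mollification gives $\mu_v=-R_vv_{xx}$, and hence the BPS decompositions
\begin{equation}\label{bps}
e_\e(v)\pm\mu_v=\frac1{2\e}(R_v\mp\e v_{xx})^2 .
\end{equation}
In particular $|\mu_v|\le e_\e(v)$.

We use two results from \cite{NY1} on solutions $u$ with $\nabla u\in (BV\cap L^\infty)(U)$. First, if $u_x^\pm$ are the right and left traces and $\mathbf n$ is the unit normal to the jump set, then \cite[Section 4]{NY1}
\begin{equation}\label{jump}
\mu_u=\tfrac1{12}(u_x^+-u_x^-)^3\,|\mathbf n_x|\,\mathcal H^1\llcorner J_{\nabla u}.
\end{equation}
Second, if $U$ is a bounded $C^2$ domain, then by \cite[Theorem 5.1]{NY1} there are $u_\e\in C^2(U)$ with
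\begin{equation}\label{bvrec}
u_\e\to u\ \text{ in }W^{1,p}(U)\text{ for all }p<\infty,\qquad E_\e(u_\e;U)\to E_0(u;U).
\end{equation}

The next lemma allows us to estimate just one of the two parts $\mu^\pm$ of an approximation.

\begin{lemma}\label{comp}
Let $\zeta\in C_c^\infty(U;[0,1])$, $\varphi=\zeta^4$ and $0<\eta\le1$. Suppose that $v,\tilde v\in\X(U)$, that $\mu_v,\mu_{\tilde v}$ are Radon measures, that $|\tilde v-v|\le\eta$, and that
\begin{gather*}
\|v_x\|_{L^4(U)}+|\mu_v|(U)\le M,\qquad \int_UR_v^2\le M\eta,\\
\min_\pm\int\varphi\,d\mu_{\tilde v}^\pm\le M,\qquad \int\varphi R_{\tilde v}^2\le\eta\Big(M+\int\varphi\,d|\mu_{\tilde v}|\Big).
\end{gather*}
Then, with $C=C(M,\zeta)$,
\[
\int\varphi(\tilde v_x-v_x)^4\le C\eta,\qquad
\Big|\int\varphi\,d(\mu_{\tilde v}-\mu_v)\Big|\le F:=\int|\nabla\varphi||\Sigma_{\tilde v}-\Sigma_v|\le C\eta^{1/4}.
\]
Suppose in addition that $R_v=0$, $|v_x|\le M$, $|\nabla\zeta|\le M/\sigma$, $|\{\nabla\zeta\ne0\}|\le M\sigma$ and $\eta\le M\sigma$. Then the same bounds hold with $C=C(M)$ and with $(\eta/\sigma)^{1/4}$ in place of $\eta^{1/4}$.
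\end{lemma}

\begin{proof}
Let $d=\tilde v-v$ and $X=\int\varphi(d_x^4+R_{\tilde v}^2)$. Expanding the product gives
\[
\nabla d\cdot(\Sigma_{\tilde v}-\Sigma_v)=\tfrac1{12}d_x^4-\tfrac12(R_v+R_{\tilde v})d_x^2 .
\]
Test $\mu_{\tilde v}-\mu_v$ with $\varphi(d-\eta)$ if the hypothesis bounds $\mu_{\tilde v}^+$, and with $\varphi(d+\eta)$ otherwise. This is allowed because $d$ is continuous and, locally, $\nabla d\in L^2\times L^4$ and $\Sigma_v,\Sigma_{\tilde v}\in L^2\times L^{4/3}$. We obtain
\[
\int\varphi\nabla d\cdot(\Sigma_{\tilde v}-\Sigma_v)\le2\eta(2M+F).
\]
Since also $\int\varphi\,d|\mu_{\tilde v}|\le3M+F$, it follows that $X\le C\eta(1+F)$. On the other hand,
\[
|\Sigma_{\tilde v}-\Sigma_v|\le C\big((1+v_x^2)|d_x|+|d_x|^3+|v_x|(|R_v|+|R_{\tilde v}|)+|d_xR_{\tilde v}|\big).
\]
H\"older's inequality yields $F\le C(\eta^{1/2}+X^{1/4}+X^{3/4})$. Under the additional hypotheses it yields $F\le C((X/\sigma)^{1/4}+(X/\sigma)^{3/4})$. In either case $X\le C\eta$, and the bound for $F$ follows.
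\end{proof}

\section{Compactness}\label{sec:cpt}

Our standing hypothesis is
\begin{equation}\label{H}
E_\e(v;\Omega)+\|v_x\|_{L^1(\Omega)}\le M .
\end{equation}
For interior statements, a bound on $\|v\|_{L^1}$ can replace the bound on $\|v_x\|_{L^1}$, since
\begin{equation}\label{L1}
\int\varphi v_x^2=2\int(\varphi R_v+\varphi_tv)\qquad\text{for }\varphi\in C_c^\infty(\Omega).
\end{equation}

\begin{theorem}\label{cpt}
Let $\e_n\searrow0$, and let $v_n$ satisfy \eqref{H} with $\e=\e_n$. After adding constants and passing to a subsequence, $v_n\to u$ locally uniformly,
\[
\partial_xv_n\to u_x\ \text{ in }L^q_{\rm loc}(\Omega)\text{ for }1\le q<5,\qquad \partial_zv_n\to u_z\ \text{ in }L^2_{\rm loc}(\Omega),
\]
and $E_0(u;\Omega)\le\liminf E_{\e_n}(v_n;\Omega)$. If $\partial_xv_n$ is bounded in $L^p(\Omega)$ for some $p>1$, then it converges in $L^q(\Omega)$ for $1\le q<p$. If moreover $p>4$, then $\partial_zv_n$ converges in $L^2(\Omega)$.
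\end{theorem}

The theorem rests on an a priori estimate.

\begin{proposition}\label{L5}
If $0<\e\le1$, \eqref{H} holds and $\Omega'\Subset\Omega$, then $\|v_x\|_{L^5(\Omega')}\le C(M,\Omega',\Omega)$.
\end{proposition}

\begin{proof}
After mollifying and shrinking $\Omega$, we may assume that $v$ is smooth. Put $w=v_x$ and $R=R_v$. Then $w_t+ww_x=R_x$ and $\|R\|_2(1+\|w_x\|_2)\le C$. Given a cutoff $\varphi$ and $S\in C^{1,1}$, let $Q(w)=\int_0^w\xi S'(\xi)\,d\xi$. The functions $A=\varphi S(w)$ and $B=\varphi(Q(w)-S'(w)R)$ satisfy
\[
A_t+B_x=f:=-\varphi S''w_xR+\varphi_tS+\varphi_x(Q-S'R).
\]
For two choices of $S$, differentiate $\iint_{x<y}A_1(t,x)A_2(t,y)\,dx\,dy$ in time and integrate. This is Varadhan's interaction identity (see \cite{GP}), and it gives
\begin{equation}\label{inter}
\Big|\int A_1B_2-A_2B_1\Big|\le\|f_1\|_1\sup_t\|A_2(t)\|_1+\|f_2\|_1\sup_t\|A_1(t)\|_1 .
\end{equation}
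Note that $\sup_t\|A(t)\|_1\le\|f\|_1$ when $S\ge0$.

\emph{Step 1: from $L^1$ to $L^2$.} Let $\lambda\ge1$. Let $S_1$ increase from $0$ to $1$ on $[\lambda,2\lambda]$ and $S_2$ on $[3\lambda,4\lambda]$, both being constant elsewhere, with $|S_i'|\le C/\lambda$ and $|S_i''|\le C/\lambda^2$. Then
\[
A_1B_2-A_2B_1\ge\varphi^2(\lambda S_2-S_2'R).
\]
Put $m=|\{w>\lambda\}\cap\supp\varphi|$ and $K=1+\|\nabla\varphi\|_\infty$. By \eqref{inter} and Young's inequality,
\begin{align*}
\lambda\,|\{w>4\lambda,\ \varphi=1\}|&\le C\lambda^{-1}m^{1/2}+CK^2\big(\lambda^{-2}+\lambda m+\lambda^{-1}m^{1/2}\big)^2\\
&\le CK^2\big((\lambda m)^2+\lambda^{-2}\big).
\end{align*}
Take decreasing open sets $U_j$ between $\Omega'$ and $\Omega$ with successive gaps $c2^{-j/2}$. For $\lambda_j=4^j\lambda_0$ and $a_j=\lambda_j|\{w>\lambda_j\}\cap U_j|$, we get
\[
a_{j+1}\le C_02^j(a_j^2+\lambda_j^{-2}).
\]
Let $\gamma=1/(16C_0)$. Since $\sum_{k\ge0}4^k|\{w>4^k\}|\le2M$, there is $k\le C$ such that $\lambda_0=4^k$ satisfies $\lambda_0\ge1/\gamma$ and $a_0\le\gamma$. Induction gives $a_j\le\gamma8^{-j}$. Hence
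\[
\int_{\Omega'}w_+^2\le\lambda_0^2|\Omega|+16\sum_j\lambda_ja_j\le C.
\]
The reflection $x\mapsto-x$ gives the same bound for $w_-$.

\emph{Step 2: from $L^2$ to $L^5$.} Shrinking $\Omega$, we may assume $\|w\|_2\le C$. Let $\varphi$ be the cube of a cutoff, and now set
\[
X=\int\varphi^2|w|^5,\qquad K=1+\int|\nabla\varphi||w|^3\le1+CX^{1/3}.
\]
The choice $S=w^2$ gives $\sup_t\int\varphi w^2dx\le CK$. Next take the complex entropy $S_2=w_+^{2+i}$ and $S_1=\overline{S_2}$. Their second derivatives are bounded, and $S_1Q_2-S_2Q_1=\frac i5w_+^5$. By \eqref{inter} and reflection,
\[
X\le CK^2+C\int\varphi^2|w|^3|R| .
\]
At each time, the fundamental theorem of calculus gives
\[
\|\varphi^2w^3\|_{L^2_x}\le\|\varphi^{3/2}w^2\|_{L^\infty_x}\|\varphi^{1/2}w\|_{L^2_x}\le CK\big(\|w_x\|_{L^2_x}+\|w\|_{L^2_x}\big).
\]
Thus $\int\varphi^2|w|^3|R|\le CK$. Consequently $X\le C+CX^{2/3}$, and $X\le C$.
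\end{proof}

\begin{proof}[Proof of Theorem \ref{cpt}]
Proposition \ref{L5} and \eqref{holder} give a locally uniformly convergent subsequence. Apply Lemma \ref{comp} locally to $v_n$ and $v_m$, with $\eta=\|v_n-v_m\|_\infty+\e_n+\e_m$. It shows that $\partial_xv_n$ is Cauchy in $L^4_{\rm loc}$. The other convergences follow by interpolation and from $\|R_{v_n}\|_2\to0$. Finally $R_u=0$ and $\Sigma_{v_n}\to\Sigma_u$ in $L^1_{\rm loc}$, so \eqref{bps} gives the energy inequality.
\end{proof}

\begin{remark}
The exponents are optimal.

(a) For $0\ne\psi\in C_c^\infty$, the function $v=\e\psi(t/\e^3,x/\e^2)$ has $E_\e(v)$ and $\|v_x\|_5$ independent of $\e$, while $v_x\to0$ a.e. So compactness fails in $L^5$, and boundedness fails in $L^p$ for $p>5$.

(b) On $\{|t|<1,\ 1<x<2\}$, let $w_n=\min\{n,x/t\}$ for $t>0$ and $w_n=\min\{n,(x-3)/t\}$ for $t<0$. This is a Lipschitz solution of Burgers' equation, so $w_n=\partial_xv_n$ for a solution $v_n$, and $E_{1/n^2}(v_n)\le1/n$. The sequence $w_n$ is bounded in $L^p$ for every $p<1$ but unbounded in $L^1_{\rm loc}$.

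(c) On $(0,1)^2$, let $v=(h-x)_+^2/(2(t+\e))$ with $p>1$ and $h^{p+1}=\e^{p-1}$. Then $E_\e(v)\to0$ and $v_x\to0$ a.e., but $\|v_x\|_p$ has a positive finite limit. So one cannot take $q=p$, nor $p=4$ in the last assertion of the theorem.
\end{remark}

\section{The Lower Bound}\label{sec:lbd}

\begin{theorem}\label{lbd}
Let $\Omega'\Subset\Omega$ and $M>0$. There are $C,\e_0>0$ with the following property. If $0<\e\le\e_0$ and $v$ satisfies \eqref{H}, then there is a solution $u$ with $\nabla u\in(BV\cap L^\infty)(\Omega')$ such that
\[
\|u-v\|_{L^\infty(\Omega')}+\|u_x-v_x\|^4_{L^4(\Omega')}\le C\e^{2/5},\qquad E_0(u;\Omega')\le E_\e(v;\Omega)+C\e^{1/20}.
\]
\end{theorem}

By \eqref{bps} and Proposition \ref{L5}, it suffices to apply the following result on an intermediate domain. It does not involve $v_{xx}$, and so it applies to limiting configurations as well.

\begin{proposition}\label{rigid}
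Let $v\in\X(\Omega)$ satisfy $\|v_x\|_{L^4(\Omega)}+|\mu_v|(\Omega)\le M$ and $\int_\Omega R_v^2\le M\e$. Then the conclusion of Theorem \ref{lbd} holds with $|\mu_v|(\Omega)$ in place of $E_\e(v;\Omega)$.
\end{proposition}

For the rest of this section $v$ is as in the proposition, $R=R_v$, and $\e$ is small. Fix open sets $\Omega'\Subset U_0\Subset U\Subset U_1\Subset\Omega$. A \emph{path} is the graph of an $H^1$ function $x=\gamma(t)$, and its action is $\frac12\int\dot\gamma^2$. Let $A(p,q)$ be the infimum of the action over paths in $\overline{U_1}$ which run forward in time from $p$ to $q$, with $A(q,q)=0$ and $\inf\emptyset=\infty$. A straight segment has action
\[
L(p,q)=\frac{(x_q-x_p)^2}{2(t_q-t_p)} .
\]

\begin{lemma}\label{path}
If $\tau=t_q-t_p\ge0$, then $v(q)\le v(p)+A(p,q)+C\e^{2/5}\tau^{1/5}$.
\end{lemma}

\begin{proof}
We may assume that $\tau>0$ and, by mollification, that $v$ is smooth. Given a path $\gamma$ from $p$ to $q$, let $\psi=(\min\{t-t_p,t_q-t\}/\tau)^{3/4}$ and $\gamma_y=\gamma+y\psi$. Then
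\[
v(q)-v(p)\le\int\tfrac12\dot\gamma_y^2+R(t,\gamma_y)\,dt .
\]
Average over $|y|<h$. The term linear in $y$ drops out, while $\int\dot\psi^2\le C/\tau$ and $\int\psi^{-1}\le C\tau$. The right side is therefore at most
\[
\tfrac12\int\dot\gamma^2+Ch^2/\tau+C(\tau/h)^{1/2}\|R\|_2.
\]
Take $h=\e^{1/5}\tau^{3/5}$.
\end{proof}

We now define discrete backward characteristics. Set
\[
\theta=\e^{1/20},\qquad\delta=\e^{17/40},\qquad\kappa=\e^{9/10},\qquad\text{so that}\quad\theta^2\kappa=\e,\quad\kappa=\theta\delta^2 .
\]
Let $B(q,r)$ be the closed balls of the metric $\mathrm d(p,q)=\max\{|t_p-t_q|^{1/2},\delta^{-1/2}|x_p-x_q|\}$. For $q\in U_1$, let $r(q)$ be the largest $r\le\sqrt\delta$ with $\osc_{B(q,r)}v\le\delta$, and put
\[
\sigma(q)=\ell^{-2}r(q),\qquad\tau(q)=\sigma(q)^2 .
\]
The function $r$ is $1$-Lipschitz for $\mathrm d$, and $\sigma\ge\e^4$ by \eqref{holder}. For $q\in U$, consider the rectangle
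\[
T(q)=\{t_q-\tau(q)<t<t_q,\ |x-x_q|<4\sqrt\delta\,\sigma(q)\}\subset B(q,4\sigma(q)).
\]
Let $q^-$ minimize $v+L(\cdot,q)$ on the bottom side of $T(q)$, and let
\[
D(q)=v(q^-)+L(q^-,q)-v(q).
\]
The move from $q$ to $q^-$ is called a \emph{step}. The central estimate bounds the excess $D(q)$ by the energy in $T(q)$.

\begin{lemma}\label{step}
For a suitable $C$, let $\omega=C\ell\delta^2$ and $\nu=\mu_v^++C\theta(1+R^2/\e)\mathcal L^2$. Then $\rho(q):=(D(q)-\omega)/\tau(q)$ satisfies
\[
\tfrac23\,\tau(q)\,(2\rho(q))_+^{3/2}\le(1+C\theta)\,\nu(T(q)).
\]
\end{lemma}

\begin{proof}
Assume $q=0$ and $v(q)=0$, and omit $q$ from the notation. Let $s=-t$, $\Phi=-x^2/(2s)$, $G=v-\Phi$ and $y=G_x$. Since $\Phi$ is a solution,
\begin{gather}
G_t+\Phi_xy+\tfrac12y^2=R,\label{G1}\\
\partial_t\frac{y^2}2+\partial_x\Big(\Phi_x\frac{y^2}2+\frac{y^3}3-yR\Big)=\mu_v+\frac{y^2}{2s}-\frac Rs .\label{G2}
\end{gather}
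These are direct computations for smooth $v$, and they pass to $\X$ by mollification.

Let $s_0=\e^{10}$ and $t\in I=(-\tau,-s_0)$. Take a standard cutoff $\chi(x)$ supported in $|x|<4\sqrt\delta\sigma$ and equal to $1$ for $|x|\le3\sqrt\delta\sigma$. Define a regularized minimum $g$ of $G$, and a probability density $P$, by
\[
e^{-g(t)/\kappa}=\int\chi e^{-G/\kappa}dx,\qquad P=\chi e^{-(G-g)/\kappa}.
\]
Write $\langle\cdot\rangle$ for the average in $x$ with respect to $P$, and let $a(t)=\langle y^2\rangle^{1/2}$.

Since $G\le\frac32\delta$ for $|x|\le\sqrt{\delta s}$, we have $g\le2\delta$. On $\supp\chi'$ we have $G\ge\frac72\delta$. Hence
\begin{equation}\label{Px}
P_x=-yP/\kappa+O(e^{-\delta/\kappa}).
\end{equation}
As $1\le\max_xP\le\frac12\int|P_x|\,dx$, it follows that
\begin{equation}\label{maxP}
\max_xP\le(1+\theta)\frac a{2\kappa},\qquad \kappa\le a\le\frac1\kappa\int_{\supp\chi}y^2dx .
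\end{equation}
Below, $n$ denotes any function of $t$ whose $L^1(I)$ norm is $O(\e^k)$ for every $k$. The terms produced by the error in \eqref{Px} are of this kind, because $\Phi_x$, $\|y\|_4$, $\|R\|_2$ and $\|a\|_2$ are bounded by powers of $1/\e$.

Differentiating $g$ and using \eqref{G1} and \eqref{Px} gives
\begin{equation}\label{gprime}
-g'=\tfrac12a^2-\langle R\rangle-\kappa/s+n .
\end{equation}
Next test \eqref{G2} with $P$ times a function of $t$. This is allowed as in Lemma \ref{comp}. Using $\kappa P_t=-(G_t-g')P$, we obtain
\begin{equation}\label{aprime}
\frac\kappa2(a^2)'+\frac1{12}\langle y^4\rangle+\frac14a^4=\kappa\,\pi(P\mu_v)+\frac\kappa s\big(a^2-\langle R\rangle\big)+\frac12\langle R(y^2+a^2)\rangle+n,
\end{equation}
where $\pi$ projects measures onto the time axis. In particular $a\in BV(I)$.

Introduce
\[
\bar a=\frac{\delta}{\min\{s,\tau-s\}^{1/2}},\qquad f(t)=\frac\theta\e\int_{\supp\chi}R^2dx .
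\]
By \eqref{maxP}, $\langle R^2\rangle\le\theta af$. On $\{a>\bar a\}$ we have $\kappa/s\le\theta a^2$ and $2\kappa|\bar a'|\le\theta a^3$. There, the terms of \eqref{aprime} containing $R$ are at most $\theta\langle y^4\rangle+Caf$. Now use $\langle y^4\rangle\ge a^4$ and \eqref{maxP}, and divide by $a/2$. The $BV$ chain rule gives
\[
2\kappa\big((a-\bar a)_+\big)'+\big(\tfrac23-C\theta\big)a^3\mathbf 1_{\{a>\bar a\}}\le(1+\theta)\,\pi(\mu_v^+\llcorner T)+Cf+n .
\]
This holds also at jumps of $a$: since $P$ is continuous, \eqref{maxP} is valid for both one-sided limits of $a$. The function $(a-\bar a)_+$ vanishes near $t=-\tau$, and $|T|\ge\e^{13}$. Integrating, we find
\begin{equation}\label{acube}
\frac23\int_{\{a>\bar a\}}a^3\le(1+C\theta)\mu_v^+(T)+C\int_If+\theta|T| .
\end{equation}

By \eqref{holder}, $v$ varies by at most $\e$ over distances of order $s_0$. Therefore $g(-s_0)\le C\kappa\ell$ and $g(s_0-\tau)\ge D-\e$. Integrating \eqref{gprime} over $J=(s_0-\tau,-s_0)$ gives
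\[
D\le C\kappa\ell+\int_J\tfrac12a^2+(\theta af)^{1/2}\,dt .
\]
For $b>0$ we have
\[
2b(\theta af)^{1/2}\le\theta ba^2+\theta b^3+f,\qquad ba^2\le b\bar a^2+\tfrac23a^3\mathbf 1_{\{a>\bar a\}}+\tfrac13b^3 .
\]
Since $\int_J\bar a^2\le C\ell\delta^2$, estimate \eqref{acube} yields
\[
2b(D-\omega)\le(1+C\theta)\big(\nu(T)+\tfrac13b^3\tau\big).
\]
If $\rho>0$, take $b=\sqrt{2\rho}$. Otherwise there is nothing to prove.
\end{proof}

The losses $\omega$ remain small when they are summed along a characteristic.

\begin{lemma}\label{count}
If $q_j\in U$ and $q_{j+1}=q_j^-$ for $0\le j<N$, then $N\omega\le C\ell^6\delta$.
\end{lemma}

\begin{proof}
Put $L_j=L(q_{j+1},q_j)$, $D_j=D(q_j)$, $r_j=r(q_j)$ and $S=\sum(L_j+|D_j|)$. Lemma \ref{step} gives $D_j\le\omega+C\tau(q_j)+C\nu(T(q_j))$. The rectangles are disjoint, so $\sum(D_j)_+\le N\omega+C$. Also $\sum(L_j-D_j)=v(q_0)-v(q_N)\le C$. Hence $S\le C(1+N\omega)$.

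Let $\Lambda$ be a large absolute constant. Consider an index $j$ such that $r_j<\sqrt\delta$ and the window $I_j=[t_j-\Lambda r_j^2,t_j+\Lambda r_j^2]$ lies in $[t_N,t_0]$. Let $S_j$ be the part of $S$ coming from the steps whose time intervals meet $I_j$. We claim that $S_j\ge c\delta$.

We may assume $S_j\le\delta$. Let $p_-$ and $p_+$ be the earliest and latest vertices of those steps. They are within Euclidean distance $C\Lambda\delta$ of $q_j$, and $|v(p_\pm)-v(q_j)|\le S_j$. Since segments minimize action, every $p\in B(q_j,r_j)$ satisfies
\[
L(p_-,p),\ L(p,p_+)\le4S_j+2\delta/\Lambda .
\]
Lemma \ref{path}, applied to both segments, gives
\[
\delta=\osc_{B(q_j,r_j)}v\le10S_j+4\delta/\Lambda+C\e^{2/5}(\Lambda\delta)^{1/5}.
\]
The last term is $o(\delta)$, which proves the claim.

Now fix a dyadic number $r$ and consider the indices with $r/2<r_j\le r$ and $r_j<\sqrt\delta$. Their times $t_j$ are separated by $cr^2\ell^{-4}$. So at most $C\ell^4$ of their windows leave $[t_N,t_0]$, and each step meets at most $C\ell^4$ of their windows. By the claim, there are at most $C\ell^4(1+S/\delta)$ such indices. At most $C\ell$ values of $r$ occur, and at most $C\ell^4/\delta$ indices have $r_j=\sqrt\delta$. Thus $N\le C\ell^5(1+N\omega)/\delta$. Since $\ell^5\omega/\delta\to0$, we conclude that $N\le C\ell^5/\delta$.
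\end{proof}

The last ingredient produces a solution from data on polygonal paths. Its proof is in the Appendix.

\begin{lemma}\label{value}
Let $\Gamma_i\subset U_1$ be finitely many nontrivial polygonal paths, with earliest points $e_i$. Let $h_i$ be continuous on $\Gamma_i$ and affine on each segment. On a segment of velocity $\xi$, define $\rho$ by $\frac d{dt}h_i=\frac12\xi^2-\rho$. Set
\begin{equation}\label{udef}
u(q)=\min\Big\{\inf_{p\in\overline{U_1}\setminus U_0}\big(v(p)+A(p,q)\big),\ \min_i\inf_{p\in\Gamma_i}\big(h_i(p)+A(p,q)\big)\Big\},
\end{equation}
and suppose that $u(e_i)<h_i(e_i)$ whenever $e_i\in U_0$. Then $u$ is a solution in $U_0$ with $\nabla u\in(BV\cap L^\infty)_{\rm loc}(U_0)$. Moreover, $\mu_u^+$ is at most the sum of the measures $\frac23(2\rho)_+^{3/2}dt$ on the segments.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{rigid}]
\emph{Step 1: choice of the paths.} Place an active particle of weight one at each point of $\e^{10}\mathbb Z^2\cap U$. As long as active particles remain, choose one whose position $q$ has the latest time, and apply the first applicable rule:
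\begin{enumerate}
\item If $q\notin U$, retire the particle.
\item If another active particle lies in $B(q,20\sigma(q))$, retire the lighter of the two, breaking ties arbitrarily. Add its weight to that of the other, which we call its \emph{heir}.
\item Move the particle to $q^-$.
\end{enumerate}
The process terminates because $\tau\ge\e^8$. Let $\Gamma_i$ be the polygonal path traced by particle $i$, and $e_i$ its final position. Let $k_i$ be the number of its successive heirs. As in the union-by-size algorithm, the weight at least doubles from a particle to its heir, so $k_i\le C\ell$.

The rectangles of all the steps taken are disjoint. To see this, suppose that the step from $q'$ is taken after the step from $q$, and that $T(q)$ meets $T(q')$. Then $t_{q'}>t_q-\tau(q)$, so the two particles are different. Since $\sigma$ is $\ell^{-2}$-Lipschitz, it equals $(1+o(1))\sigma(q)$ at all points involved, and $\mathrm d(q,q')\le9\sigma(q)$. When the step from $q$ was taken, the second particle had time at most $t_q$. Two steps last longer than $\tau(q)$, so it took at most one step from there to $q'$. It was therefore in $B(q,14\sigma(q))$, and rule 2 would have applied.

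\emph{Step 2: choice of the data.} Let $\beta=\ell^7\delta$. At the vertex $q$ of $\Gamma_i$ which is $j$ steps from $e_i$, set
\[
h_i(q)=v(q)+k_i\beta+j\omega ,
\]
and interpolate linearly. On the segment from $q^-$ to $q$, the number $\rho$ of Lemma \ref{value} is then $\rho(q)$. By Lemma \ref{count},
\begin{equation}\label{hbound}
v-\delta\le h_i\le v+k_i\beta+C\ell^6\delta\qquad\text{on }\Gamma_i .
\end{equation}
Define $u$ by \eqref{udef}, using only the particles that moved.

We show by induction on $k_i$ that every particle satisfies $u\le h_i$ on $\Gamma_i$, with strict inequality at $e_i$ if $e_i\in U_0$. By \eqref{udef}, only the point $e_i$ needs attention. If $e_i\notin U_0$, then $u(e_i)\le v(e_i)\le h_i(e_i)$. This covers the case $k_i=0$.

Suppose $e_i\in U_0$, and put $\sigma=\sigma(e_i)$. Pass from $e_i$ to the position of the heir at the moment of retirement. Follow its later steps, pass to its heir, and continue in this way. The sequence can end only outside $U$. While it stays in $B(e_i,r(e_i)/2)\subset U$, every move has $\mathrm d$-length at most $C\sigma$. Each step lowers the time by at least $\sigma^2/4$, and each of the at most $C\ell$ passages raises it by at most $C\sigma^2$. After at most $C\ell$ moves we therefore reach a point $p$ with
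\[
t_p\le t_{e_i}-\sigma^2,\qquad\mathrm d(p,e_i)\le C\ell\sigma<r(e_i)/2 .
\]
Thus $L(p,e_i)\le C\ell^2\delta$ and $|v(p)-v(e_i)|\le\delta$. The point $p$ lies on the path of a particle with fewer heirs. By the induction hypothesis and \eqref{hbound},
\[
u(e_i)\le u(p)+L(p,e_i)\le v(e_i)+(k_i-1)\beta+C\ell^6\delta<h_i(e_i).
\]
This completes the induction, so Lemma \ref{value} applies.

\emph{Step 3: the estimates.} Lemma \ref{path} and \eqref{hbound} give $u\ge v-C\e^{2/5}$. Every $q\in U_0$ has a lattice point $p$ with $\e^{10}\le t_q-t_p\le2\e^{10}$ and $|x_q-x_p|\le\e^{10}$. Hence
\[
u(q)\le u(p)+L(p,q)\le v(q)+C\ell^8\delta\le v(q)+\e^{2/5}.
\]
Let $\varphi=\zeta^4$, where $\zeta\in C_c^\infty(U_0;[0,1])$ equals $1$ on $\Omega'$. The rectangles are disjoint and have diameter at most $C\delta$. Lemmas \ref{value} and \ref{step} therefore give
\[
\int\varphi\,d\mu_u^+\le(1+C\theta)\int(\varphi+C\delta)\,d\nu\le\int\varphi\,d\mu_v^++C\theta .
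\]
Apply Lemma \ref{comp} with $\tilde v=u$ and $\eta=C\e^{2/5}$. It gives the $L^4$ estimate. Since $|\mu|=2\mu^+-\mu$, it also gives
\[
\int\varphi\,d|\mu_u|\le\int\varphi\,d|\mu_v|+C\theta+C\e^{1/10}.\qedhere
\]
\end{proof}

\begin{remark}\label{opt1}
The distance $\e^{2/5}$ is optimal, whatever energy is allowed for $u$. Suppose $0\in\Omega'$, and let $v=\e^{2/5}t\,\psi(x/\e^{1/5})$ with $\psi\in C_c^\infty(\R)$ and $\psi(0)=1$. Then \eqref{H} holds uniformly in $\e$. Every solution $u$ is continuous and locally nonincreasing in $t$, so $\|u-v\|_{L^\infty(\Omega')}\ge c\e^{2/5}$.
\end{remark}

\section{The Upper Bound and the $\Gamma$-limit}\label{sec:ubd}

\begin{theorem}\label{ubd}
Let $\Omega'\Subset\Omega$ and $M>0$. There are $C,\e_0>0$ with the following property. If $E_0(u;\Omega)+\|u_x\|_{L^1(\Omega)}\le M$, then $\|u_x\|_{L^5(\Omega')}\le C$, and for $0<\e\le\e_0$ there is $v\in H^1(\Omega')$ such that
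\[
\|v-u\|_{L^\infty(\Omega')}+\|v_x-u_x\|^4_{L^4(\Omega')}\le C\e|\log\e|,\qquad E_\e(v;\Omega')\le E_0(u;\Omega)+C(\e|\log\e|)^{1/4}.
\]
\end{theorem}

Fix an open rectangle $\mathcal Q\Supset\Omega$. Let $W$ be the space of functions with $v,v_t,v_x,v_{xx}\in L^2(\mathcal Q)$. Such functions are continuous on $\overline{\mathcal Q}$ and have $v_x\in L^6$. Given $v^0\in W$ and $0\le V\in L^\infty$, the obstacle problem
\begin{equation}\label{obst}
\max\{v-v^0,\ R_v-\e v_{xx}-V\}=0\ \text{ a.e.},\qquad v=v^0\text{ on the bottom and sides of }\mathcal Q,
\end{equation}
has a solution in $W$. Indeed, the substitution $Z=e^{-v/(2\e)}$ turns it into
\[
\min\{Z-Z^0,\mathcal PZ\}=0,\qquad \mathcal P=\partial_t-\e\partial_x^2+V/(2\e).
\]
Testing the penalized equation $\mathcal PZ=k(Z^0-Z)_+$ with $(Z^0-Z)_+$ bounds its right side in $L^2$ by $\|\mathcal PZ^0\|_2$. The parabolic $L^2$ estimate then allows us to let $k\to\infty$.

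The distance to the obstacle is controlled by an exponentially weighted estimate, in the manner of Davies \cite{Dav}.

\begin{lemma}\label{dev}
Let $f$ be Lipschitz on $\mathcal Q$, with $R_f\le V$ and $\|f_x\|_4+\|f_t\|_2\le\e^{-2}$. Let $v\in W$ satisfy $R_v-\e v_{xx}=V$ a.e.\ on $\{v<f\}$, and let $v\ge f$ on the bottom and sides of $\mathcal Q$. Then, for small $\e$, we have $v\ge f-C\e\ell$ in $\Omega$, where $C=C(\Omega,\mathcal Q)$.
\end{lemma}

\begin{proof}
Let $Y=e^{(f-v)/(2\e)}$. On $\{Y>1\}$ we have
\[
2\e Y_t\le Y\big(\tfrac12v_x^2-\tfrac12f_x^2-\e v_{xx}\big),\qquad 2\e Y_x=Y(f_x-v_x).
\]
Multiplying the inequality by $(Y-1)_+$ and integrating by parts gives
\[
\frac d{dt}\int(Y-1)_+^2dx\le\int_{\{Y>1\}}\big(f_xY_x-2\e Y_x^2\big)\,dx\le\frac1{8\e}\int f_x^2\,dx .
\]
Hence $\int_{\mathcal Q}(Y-1)_+^2\le C\e^{-5}$.

For $q\in\Omega$, let $K=[t_q-r^2/\e,t_q]\times[x_q-r,x_q+r]$ with $r=\e^{30}$. By \eqref{holder}, $\osc_Kf\le\e$. Since $V\ge0$, the function $(e^{(\min_Kf-v)/(2\e)}-1)_+$ is a subsolution of $\partial_t-\e\partial_x^2$ in $K$. It is bounded by $(Y-1)_+$. By the mean value inequality, its value at $q$ is at most $\e^{-C}$. Taking logarithms finishes the proof.
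\end{proof}

\begin{proof}[Proof of Theorem \ref{ubd}]
We first allow the constants to depend also on $\|u_x\|_{L^4(\Omega)}$, assumed finite. Choose $\Omega'\Subset U\Subset U_1\Subset\Omega$, with $U_1$ a smooth domain. Take cutoffs $\zeta\in C_c^\infty(U)$ and $\chi\in C_c^\infty(U_1)$ equal to $1$ on $\Omega'$ and on $U$, respectively, and let $\varphi=\zeta^4$. After adding a constant, $|u|\le C$ on $U_1$.

\emph{Step 1: a smooth obstacle.} Since $R_u=0$, Proposition \ref{rigid} applies to $u$ with an arbitrarily small parameter. It gives a solution $u'$ with $\nabla u'\in(BV\cap L^\infty)(U_1)$ for which $\|u'-u\|_\infty$, $\|u'_x-u_x\|_4$ and $(E_0(u';U_1)-E_0(u;\Omega))_+$ are as small as we wish. Set
\[
f=\chi u',\qquad V=(R_f)_+ .
\]
Then $V$ is bounded and vanishes in $U$, and $f$ satisfies the hypotheses of Lemma \ref{dev}.

Next apply \eqref{bvrec} to $u'$, again with an arbitrarily small parameter, and multiply by $\chi$. In view of \eqref{bps}, we obtain $v^0\in C^2_c(U_1)$ with $|v^0-f|\le\e^2$ in $\mathcal Q$, $|v^0-u|\le\e^2$ in $U$, and
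\begin{equation}\label{v0}
\int_UR_{v^0}^2\le\e^2,\qquad|\mu_{v^0}|(U)\le E_0(u;\Omega)+\e,\qquad\Big|\int\varphi\,d(\mu_{v^0}-\mu_u)\Big|\le\e .
\end{equation}

\emph{Step 2: two obstacle problems.} Let $v^1$ solve \eqref{obst}, and let $v^2\in W$ solve
\[
\max\{v^1-v^2,\ R_{v^2}+\e v^2_{xx}-V\}=0,\qquad v^2=v^1\text{ on the top and sides of }\mathcal Q .
\]
The symmetry $v(t,x)\mapsto-v(-t,x)$ turns this problem into one of the form \eqref{obst}. We have $v^1\le v^0$ and $v^1\le v^2$.

Lemma \ref{dev} applies to $v^1+\e^2$ and gives $v^1\ge f-C\e\ell$. On $\{v^2>f+\e^2\}$ we have $v^2>v^1$, so the reflected lemma gives $v^2\le f+C\e\ell$. Thus
\[
|v^j-u|\le\eta:=C\e\ell\quad\text{in }U,\qquad j=1,2.
\]

\emph{Step 3: the energy.} Write $R_j$ and $\mu_j$ for $R_{v^j}$ and $\mu_{v^j}$. The following statements hold a.e.\ in $U$. On $\{v^1<v^0\}$ we have $R_1=\e v^1_{xx}$, so $\mu_1\le0$. On $\{v^2>v^1\}$ we have $R_2=-\e v^2_{xx}$, so $\mu_2\ge0$. Where two functions in $W$ agree, so do their derivatives $\partial_t$, $\partial_x$ and $\partial_x^2$. Therefore
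\begin{equation}\label{signs}
\mu_1^+\le\mu_0^+,\qquad\mu_2^-\le\mu_1^-,\qquad R_j^2\le R_0^2+\e|\mu_j| .
\end{equation}
Outside $\{v^2=v^1=v^0\}$, the function $v^2$ satisfies one of the two BPS equations, and $e_\e(v^2)=|\mu_2|$. On that set both differential inequalities hold for $v^0$, so $\e|v^0_{xx}|\le-R_0$. Hence
\begin{equation}\label{equi}
e_\e(v^2)\le|\mu_2|+R_0^2/\e .
\end{equation}

By \eqref{v0} and \eqref{signs}, Lemma \ref{comp} applies to the pair $u,v^1$. It gives
\[
\int\varphi\mu_2^-\le\int\varphi\mu_1^-=\int\varphi\mu_1^+-\int\varphi\mu_1\le\int\varphi\mu_0^-+C\eta^{1/4}.
\]
The lemma therefore applies to the pair $u,v^2$ as well. It gives the $L^4$ estimate and
\[
\int\varphi|\mu_2|=2\int\varphi\mu_2^--\int\varphi\mu_2\le\int\varphi|\mu_0|+C\eta^{1/4}.
\]
By \eqref{v0} and \eqref{equi}, $v=v^2$ has the required properties.

\emph{Step 4: dependence of the constants.} For general $u$ we have $u_x\in L^4_{\rm loc}$, so Steps 1--3 apply on compactly contained subdomains. Apply Proposition \ref{L5} to the resulting functions $v$ and let $\e\to0$. This bounds $u_x$ locally in $L^5$ in terms of $M$ and the domains alone. Repeating Steps 1--3 on an intermediate domain gives the stated constants.
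\end{proof}

We now pass to the boundary. Call $\Omega$ \emph{strictly star-shaped} if, after a translation, $\lambda\overline\Omega\subset\Omega$ for $0<\lambda<1$. Every convex domain has this property.

\begin{theorem}\label{gamma}
\begin{enumerate}
\item[(i)] If $\Omega$ is strictly star-shaped, then $E_\e(\cdot;\Omega)$ $\Gamma$-converges to $E_0(\cdot;\Omega)$ in $L^1_{\rm loc}(\Omega)$.
\item[(ii)] If $\Omega$ is Lipschitz, $u\in W^{1,\infty}(\Omega)$ and $E_0(u;\Omega)<\infty$, then there are $v_\e\to u$, uniformly and in $H^1(\Omega)$, with $E_\e(v_\e;\Omega)\to E_0(u;\Omega)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The liminf inequality holds on any domain, by \eqref{L1} and Theorem \ref{cpt} applied on an exhaustion of $\Omega$.

(i) The function $u_\lambda=\lambda^{-1}u(\lambda\,\cdot)$ is defined on $\lambda^{-1}\Omega\Supset\Omega$, where its energy is $\lambda^{-1}E_0(u;\Omega)$. Apply Theorem \ref{ubd} to $u_\lambda$, and let $\lambda\to1$ slowly as $\e\to0$.

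(ii) Let $\sigma=\e\ell^2$ and $\Omega'=\{q\in\Omega:\dist(q,\partial\Omega)>\sigma\}$. Repeat Steps 1--3 above with cutoffs whose gradients are $O(1/\sigma)$, and use the last part of Lemma \ref{comp}. This gives $v$ with
\[
E_\e(v;\Omega')\le E_0(u;\Omega)+C\ell^{-1/4},\qquad\|v-u\|_{L^\infty(\Omega')}+\|v_x-u_x\|_{L^4(\Omega')}^4\le\sigma .
\]
Cover $\Omega$ by a fixed fine grid of squares $Q$. By the uniform cone condition, there are fixed vectors $b_Q$ such that $(2Q\cap\Omega)+\sigma b_Q\subset\Omega'$ for small $\e$. Let $v_Q=v(\cdot+\sigma b_Q)$, so that $|v_Q-u|\le C\sigma$. We also have
\begin{equation}\label{overlap}
\int_{2Q\cap2Q'\cap\Omega}|\partial_xv_Q-\partial_xv_{Q'}|^4\le C\sigma .
\end{equation}
Indeed, it suffices to check this for the corresponding translates of $u$. Within distance $\sigma$ of the boundary of the region it follows from the boundedness of $u_x$, and elsewhere from the last part of Lemma \ref{comp}.

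Shift the grid by at most a quarter of its side, and mollify the indicators of its squares at scale $\lambda=\ell^{-3}$. This gives a partition of unity $\zeta_Q$. At each point, let $\Delta$ be the largest of the differences $|\partial_xv_Q-\partial_xv_{Q'}|$ with $\zeta_Q\zeta_{Q'}\ne0$. Averaging over the shift and using \eqref{overlap}, we can arrange that $\int_\Omega\Delta^4\le C\lambda\sigma$. For $v_\e=\sum\zeta_Qv_Q$ we have
\begin{align*}
R_{v_\e}&=\sum\zeta_QR_{v_Q}+O\Big(\Delta^2+\frac\sigma\lambda\Big(1+\sum\zeta_Q|\partial_xv_Q|\Big)\Big),\\
\partial_x^2v_\e&=\sum\zeta_Q\partial_x^2v_Q+O\Big(\frac\Delta\lambda+\frac\sigma{\lambda^2}\Big).
\end{align*}
The energy of the error terms is at most $C\e^{-1}(\lambda\sigma+\sigma^2\lambda^{-2})+C\e\lambda^{-4}$, which tends to zero. Since $\sum\zeta_Q(\cdot-\sigma b_Q)\le1+C\sigma/\lambda$, convexity bounds the energy of the main terms by $(1+o(1))E_\e(v;\Omega')$. Finally, $v_\e\to u$ uniformly, $\partial_xv_\e\to u_x$ in $L^4$, and $R_{v_\e}\to0$ in $L^2$. Hence $v_\e\to u$ in $H^1$.
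\end{proof}

It remains to show that the logarithm in Theorem \ref{ubd} is necessary.

\begin{proposition}\label{opt2}
Let $\Omega'\Subset\Omega$ and $0<\alpha\le1/5$. There are $c,M>0$ and, for all small $\e$, solutions $u_\e$ with $E_0(u_\e;\Omega)+\|\partial_xu_\e\|_{L^1(\Omega)}\le M$ such that
\[
\|v-u_\e\|_{L^\infty(\Omega')}\le c\,\e|\log\e|\quad\Longrightarrow\quad E_\e(v;\Omega')\ge E_0(u_\e;\Omega)+\e^\alpha .
\]
\end{proposition}

\begin{proof}
Assume $0\in\Omega'$. Choose $\psi\in C_c^\infty(\R)$ with $\psi=-x^2/2$ on $[-1,1]$ and $\psi''\ge-1$ everywhere. Let $\bar u$ be the forward Hopf--Lax solution with datum $\psi$ for $t>0$, and the backward one for $t<0$. It is bounded, and it is smooth near $t=0$. The entropy inequality on each half-plane gives $E_0(\bar u;\R^2)\le\int\psi'^2$. With $s=1-t$, we have $\bar u=-x^2/(2s)$ for $0<s<1$ and $|x|\le s$.

Let $\lambda=\e^{1-\alpha}$ and $u_\e=\lambda\bar u(t/\lambda^3,x/\lambda^2)$. This scaling preserves $E_0$ and $\sup_t\int u_x^2\,dx$, and it turns $E_\e$ into $E_{\bar\e}$ with $\bar\e=\e^\alpha$. Let $v$ be as in the statement, and let $\bar v$ be its rescaling. Then $d=\bar v-\bar u$ satisfies $|d|\le c\bar\e\ell$. We may assume that $E_\e(v;\Omega')\le M+1$.

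Let $\varphi$ be a fixed cutoff in $\Omega'$, as in Lemma \ref{comp}, equal to $1$ near $0$. That lemma, applied to the pair $0,v$ with $\eta=C\lambda$, gives $\int|\nabla\varphi||\Sigma_v|\le C\lambda^{1/4}\le C\bar\e$. Use the upper sign in \eqref{bps} for $t>0$ and the lower sign for $t<0$. Integrating against $\varphi$, we obtain
\begin{equation}\label{low}
E_\e(v;\Omega')\ge\int(\varphi v_x^2)(0,x)\,dx+\frac1{2\bar\e}\int_Kf^2-C\bar\e,
\end{equation}
where $f=R_{\bar v}-\bar\e\bar v_{xx}$ and $K=\{\bar\e<s<1,\ |x|<s\}$. By convexity, the first term is at least $\int\psi'^2-2\|d\|_\infty\|\psi''\|_1$.

In $K$ we have
\[
f=d_t+\bar u_xd_x+\tfrac12d_x^2+\bar\e/s-\bar\e d_{xx}.
\]
Let $m=s^{-1}\chi(x/s)$, where $0\le\chi\in C_c^\infty(-1,1)$ and $\int\chi=1$. Then $m_t+(\bar u_xm)_x=0$ and $\int|m_{xx}|\,dx\le Cs^{-2}$. Hence, for small $c$,
\[
\int_Kfm\ge\alpha\bar\e\ell-C\|d\|_\infty\ge\tfrac12\alpha\bar\e\ell,\qquad\int_Km^2\le C\alpha\ell .
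\]
By the Cauchy--Schwarz inequality, the second term in \eqref{low} is at least $c_1\alpha\bar\e\ell$, with $c_1>0$ independent of $c$. Thus
\[
E_\e(v;\Omega')\ge E_0(u_\e;\Omega)+(c_1\alpha-Cc)\bar\e\ell-C\bar\e ,
\]
which proves the claim for small $c$ and $\e$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{value}]
The data are bounded, and every point of $U_0$ is reached from $\partial U_0$ by a path of zero action. So $u$ is bounded in $U_0$, and almost optimal paths in \eqref{udef} are uniformly H\"older continuous.

Fix $q_0=(t_0,x_0)\in U_0$, and a disc $\mathcal N\subset U_0$ around it which meets only those $\Gamma_i$ that contain $q_0$. Let $r$ be small and $q$ close to $q_0$. After time $t_0-r$, an almost optimal path to $q$ stays in $\mathcal N$ and may be straightened. Thus, near $q_0$, $u$ is the minimum of the functions
\begin{align*}
H(q)&=\inf\{u(p)+L(p,q):p\in\mathcal N,\ t_p=t_0-r\},\\
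V_i(q)&=\inf\{h_i(p)+L(p,q):p\in\Gamma_i,\ t_0-r\le t_p\le t_q\},\qquad \Gamma_i\ni q_0 .
\end{align*}
Here $L(q,q)=0$, and $L=\infty$ for distinct points with equal times. The function $H$ is an infimum of solutions which are uniformly smooth near $q_0$. It is therefore a semiconcave solution, and its gradient is in $BV\cap L^\infty$.

Suppose $e_i\ne q_0$. Then $V_i$ is continuous near $q_0$. Lower semicontinuity follows from compactness. Upper semicontinuity holds because the source $p=q$ can be approximated by earlier points of $\Gamma_i$.

Let $c$ be the velocity of the segment from $p$ to $q$. As $p$ moves along a segment of $\Gamma_i$,
\[
\frac d{dt_p}\big(h_i(p)+L(p,q)\big)=\tfrac12(c-\xi)^2-\rho .
\]
For $q\notin\Gamma_i$, a minimizer is either the earliest admissible point or a point where the left derivative is nonpositive. In both cases $c$ is bounded. If the minimizer is interior to a segment, then $c=\xi\pm\sqrt{2\rho}$, and $V_i$ equals the affine solution of slope $c$ which agrees with $h_i$ on that segment. Otherwise $V_i=h_i(p)+L(p,\cdot)$ for one of finitely many vertices or endpoints $p$. This last function has bounded gradient and integrable second derivatives on bounded parts of a cone $|c|\le C$.

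The sets where these finitely many formulas hold are semialgebraic, so their boundaries have finite length. Hence $V_i$ is a solution with gradient in $BV\cap L^\infty$ near $q_0$.

If $e_i=q_0$, then $\liminf_{q\to q_0}V_i(q)\ge h_i(q_0)>u(q_0)$. All such $V_i$ can be omitted near $q_0$, since the remaining functions are continuous. The class of Lipschitz functions with $BV$ gradient is closed under finite minima \cite{Sav}, and so is the class of solutions. This proves the first assertion.

If $u(q_0)<h_i(q_0)$ for every $\Gamma_i\ni q_0$, then for small $r$ we have $u=H$ near $q_0$, and $\mu_u\le0$ there by \eqref{jump}. So $\mu_u^+$ is concentrated on the jump points in the sets $\Gamma_i\cap\{u=h_i\}$. At $\mathcal H^1$-a.e.\ such point the jump set is tangent to $\Gamma_i$, so that $u_x^\pm=\xi\pm a$ for some $a$. Moreover the tangential derivatives of $u$ and $h_i$ agree:
\[
\tfrac12(\xi^2-a^2)=\tfrac12\xi^2-\rho .
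\]
Thus $a^2=2\rho$. By \eqref{jump}, the density of $\mu_u^+$ with respect to $dt$ is at most $\frac1{12}(2|a|)^3=\frac23(2\rho)^{3/2}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADM} L. Ambrosio, C. De Lellis and C. Mantegazza, \emph{Line energies for gradient vector fields in the plane}, Calc. Var. PDE 9 (1999).
\bibitem{BBMN} G. Bellettini, L. Bertini, M. Mariani and M. Novaga, \emph{$\Gamma$-entropy cost for scalar conservation laws}, Arch. Ration. Mech. Anal. 195 (2010).
\bibitem{BM} E. A. Brener and V. I. Marchenko, \emph{Nonlinear theory of dislocations in smectic crystals: an exact solution}, Phys. Rev. E 59 (1999).
\bibitem{CD} L.-P. Chaintron and S. Daudin, \emph{Optimal rate of convergence in the vanishing viscosity for quadratic Hamilton--Jacobi equations}, arXiv:2502.09103.
\bibitem{CG} M. Cirant and A. Goffi, \emph{Convergence rates for the vanishing viscosity approximation of Hamilton--Jacobi equations: the convex case}, preprint (2025).
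\bibitem{CDL} S. Conti and C. De Lellis, \emph{Sharp upper bounds for a variational problem with singular perturbation}, Math. Ann. 338 (2007).
\bibitem{DDV} S. Das, D. Dauvergne and B. Vir\'ag, \emph{Upper tail large deviations of the directed landscape}, arXiv:2405.14924.
\bibitem{DT} S. Das and L.-C. Tsai, \emph{Solving marginals of the LDP for the directed landscape}, arXiv:2405.17041.
\bibitem{Dav} E. B. Davies, \emph{Explicit constants for Gaussian upper bounds on heat kernels}, Amer. J. Math. 109 (1987).
\bibitem{DOW} C. De Lellis, F. Otto and M. Westdickenberg, \emph{Minimal entropy conditions for Burgers equation}, Quart. Appl. Math. 62 (2004).
\bibitem{DKMO} A. DeSimone, R. V. Kohn, S. M\"uller and F. Otto, \emph{A compactness result in the gradient theory of phase transitions}, Proc. Roy. Soc. Edinburgh Sect. A 131 (2001).
\bibitem{GP} F. Golse and B. Perthame, \emph{Optimal regularizing effect for scalar conservation laws}, Rev. Mat. Iberoam. 29 (2013).
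\bibitem{JK} W. Jin and R. V. Kohn, \emph{Singular perturbation and the energy of folds}, J. Nonlinear Sci. 10 (2000).
\bibitem{LO} X. Lamy and F. Otto, \emph{On the regularity of weak solutions to Burgers' equation with finite entropy production}, Calc. Var. PDE 57 (2018); arXiv:1704.07633.
\bibitem{Mar} E. Marconi, \emph{The rectifiability of the entropy defect measure for Burgers equation}, J. Funct. Anal. 283 (2022).
\bibitem{NY1} M. Novack and X. Yan, \emph{Compactness and sharp lower bound for a 2D smectics model}, arXiv:2007.07962.
\bibitem{NY2} M. Novack and X. Yan, \emph{A smectic liquid crystal model in the periodic setting}, arXiv:2205.01872.
\bibitem{Pol} A. Poliakovsky, \emph{A general technique to prove upper bounds for singular perturbation problems}, J. Anal. Math. 104 (2008).
\bibitem{SK} C. D. Santangelo and R. D. Kamien, \emph{Bogomol'nyi, Prasad, and Sommerfield configurations in smectics}, Phys. Rev. Lett. 91 (2003).
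\bibitem{Sav} G. Savar\'e, \emph{On the regularity of the positive part of functions}, Nonlinear Anal. 27 (1996).
\end{thebibliography}

\end{document}
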